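\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,width=15cm,top=3cm,bottom=3cm]{geometry}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Capacitary potentials of thin windows and free boundary points of odd frequency in the Signorini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the free boundary of the thin obstacle problem with zero obstacle in $\RR^{n+1}$, $n\ge2$, can contain points of every odd frequency $2m+1\ge3$, and we determine which blow-ups occur at such points. We then prove that these points always lie on countably many Lipschitz graphs of dimension $n-2$, and that this dimension is attained. Both results come from a superlinear estimate for the capacitary potential generated by the set where the solution leaves the obstacle.
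\end{abstract}

\section{Introduction and main results}

This paper deals with the free boundary of the thin obstacle (or Signorini) problem at points where the solution vanishes to an odd integer order. In the first part we construct free boundary points of this kind. In the second part we find how large their set can be. Near such a point the solution satisfies a Dirichlet condition on most of a hyperplane and a Neumann condition on some narrow windows. Both parts treat these windows as a perturbation of small capacity.

\subsection{Existence of free boundary points of odd frequency}

We write $X=(x,y)\in\RR^n\times\RR$ and identify $\RR^n$ with $\{y=0\}$. For $\xi\in\RR^n$, let $B_r(\xi)$ be the open ball of $\RR^{n+1}$, and let $B_r^+(\xi)$ and $B'_r(\xi)$ be its intersections with $\{y>0\}$ and $\{y=0\}$. The centre is omitted when it is $0$. We consider nonzero $H^1$ solutions of
\begin{equation}\label{eq:sig}
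\begin{cases}
\Delta u=0,&\text{in }B_1^+,\\
u\ge0,\quad \partial_yu\le0,\quad u\,\partial_yu=0,&\text{on }B_1'.
\end{cases}
\end{equation}
They are locally $C^{1,1/2}$ up to $B_1'$ \cite{AC}. We refer to \cite{FR} for existence and for the comparison principle. The \emph{contact set} is $\{x\in B_1':u(x,0)=0\}$, and the \emph{free boundary} $\Gamma(u)$ is its boundary in $B_1'$. The \emph{frequency} at a contact point $\xi$ is
\[
\lim_{r\to0^+}\frac{r\int_{B_r^+(\xi)}|\nabla u|^2}{\int_{\partial B_r(\xi)\cap\{y>0\}}u^2},
\]
and it equals the order of vanishing of $u$ at $\xi$. We denote by $\Gamma_\lambda(u)$ the set of free boundary points of frequency $\lambda$.

For $n=1$ the homogeneous solutions of degree larger than one have degree $2m-\frac12$, $2m$ or $2m+1$, with $m\ge1$. In every dimension, the set $\Gamma_{3/2}(u)$ is described in \cite{ACS} and the sets $\Gamma_{2m}(u)$ in \cite{GP}. To discuss the third family we associate with a polynomial $p$ on $\RR^n$ the harmonic polynomial
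\[
U_p(x,y)=-\sum_{j\ge0}\frac{(-1)^jy^{2j+1}}{(2j+1)!}\,\Delta^jp(x).
\]
It is odd in $y$ and satisfies $-\partial_yU_p(\cdot,0)=p$. Figalli, Ros-Oton and Serra classified the blow-ups of odd frequency and proved their uniqueness. Savin and Yu obtained a rate of convergence; see also \cite{CV}.

\begin{thm}{\rm\cite[Appendix B]{FRS}, \cite{SY}}\label{t:known}
Let $\xi$ be a contact point of frequency $2m+1$. There are $\beta>0$ and a nonzero homogeneous polynomial $p_\xi\ge0$ of degree $2m$ such that
\[
u(\xi+X)=U_{p_\xi}(X)+O(|X|^{2m+1+\beta})\quad\text{as }X\to0.
\]
\end{thm}

The blow-up $U_{p_\xi}$ vanishes on the whole hyperplane, so it has no free boundary. Thus Theorem \ref{t:known} does not tell whether a point of odd frequency can belong to $\Gamma(u)$. For $n=1$ it cannot. For $n\ge2$ the question has, to the best of our knowledge, remained open; see the discussions in \cite{FS,FRO,FR,SY}. Our first result answers it, for each possible blow-up.

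\begin{thm}\label{t:exist}
Let $m\ge1$ and let $p_0\ge0$ be a nonzero homogeneous polynomial of degree $2m$ on $\RR^n$. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item there is a solution $u$ of \eqref{eq:sig} with $0\in\Gamma_{2m+1}(u)$ and blow-up $U_{p_0}$ at $0$;
\item $p_0$ vanishes at some point of $\RR^n\setminus\{0\}$.
\end{enumerate}
In particular, for all $n\ge2$ and $m\ge1$ there is a solution with $\Gamma_{2m+1}(u)\ne\emptyset$.
\end{thm}

That (i) implies (ii) follows from a standard barrier argument. The converse is obtained by prescribing the expansion of $u$ up to an order at which it violates the sign condition on $\partial_yu$.

\begin{thm}\label{t:jet}
Let $m\ge1$, $N>2m$ be integers and $\delta=\frac1{12m}$. Let $p$ be a polynomial of degree at most $N$ whose lowest nonzero homogeneous part has degree $2m$, and assume that $p(x)\ge-C|x|^N$ near $0$. Then the Signorini problem has a solution in some half-ball $B_r^+$ such that
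\[
u(X)=U_p(X)+O(|X|^{N+1+\delta})\quad\text{as }X\to0.
\]
If moreover $\liminf_{x\to0}|x|^{-N}p(x)<0$, then $0\in\Gamma_{2m+1}(u)$.
\end{thm}

\begin{rem}
The simplest example is $n=2$ and $p=x_1^2-x_2^3$. It gives a free boundary point of frequency $3$ in $\RR^3$.
\end{rem}

The picture of small windows is suggested by the work of Abatangelo, Felli, Hillairet and L\'ena \cite{AFHL} on Dirichlet eigenvalues. They measure the effect on an eigenfunction $u$ of a Dirichlet condition on a set $K$ by the potential $V_{K,u}$, which equals $u$ on $K$, is harmonic elsewhere, and vanishes on the outer boundary. This potential is governed by the way $u$ vanishes near $K$, and its $L^2$ norm is of lower order when $K$ shrinks to a set of zero capacity. We use the same potential with $K=B'_r(\xi)$. It is generated by the windows $\{u>0\}\cap K$, which concentrate on the zero set of $p_\xi$, a set of zero capacity in $\RR^{n+1}$. Since the windows are unknown, the estimates of \cite{AFHL} do not apply directly. Proposition \ref{p:gain} is a pointwise substitute with a rate. We combine it with a shooting argument in the spirit of Wa\.zewski \cite{W}.

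\subsection{Size of the set of points of odd frequency}

Focardi and Spadaro proved that $\Gamma(u)$ is $(n-1)$-rectifiable and that most of its points have one of the planar frequencies.

\begin{thm}{\rm\cite{FS}}\label{t:FS}
Outside a set of Hausdorff dimension at most $n-2$, every point of $\Gamma(u)$ has frequency $2m-\frac12$, $2m$ or $2m+1$ for some $m\ge1$.
\end{thm}

By \cite{SY,CV}, the contact points of frequency $2m+1$ are covered by $C^{1,\alpha}$ manifolds of dimension at most $n-1$. For contact points this is optimal, as $U_{x_1^{2m}}$ shows, and $n-1$ is also the best bound we know of in the literature for $\Gamma_{2m+1}(u)$. (Better bounds hold for almost every member of a monotone family of solutions \cite{FRO}.) Our second main result gives the optimal dimension for every solution.

\begin{thm}\label{t:size}
Let $n\ge2$, $m\ge1$, and let $u$ solve \eqref{eq:sig}. Then $\Gamma_{2m+1}(u)$ is contained in a countable union of Lipschitz graphs of dimension $n-2$. In particular it is at most countable if $n=2$. Moreover, there is a solution for which $\Gamma_{2m+1}(u)$ contains $B_1'\cap\{x_1=x_2=0\}$.
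\end{thm}

Together with Theorem \ref{t:FS}, this removes the odd frequencies from the list.

\begin{cor}
Outside a set of Hausdorff dimension at most $n-2$, every point of $\Gamma(u)$ has frequency $2m-\frac12$ or $2m$ for some $m\ge1$.
\end{cor}

The difficult points in Theorem \ref{t:size} are those where $p_\xi$ depends on one variable. There we measure how far the normal derivative is from vanishing to order $2m$ along a hypersurface. Either this defect has a leading polynomial, which confines the nearby points of the same frequency, or it vanishes to infinite order. Alternatives of this type are used for the classical obstacle problem in \cite{FRS,FZ}. The main step here is Proposition \ref{p:flat}, which shows that the second case never occurs at a free boundary point.

\section{The capacitary potential of a thin ball}

From now on $k=2m$, $\delta=\frac1{6k}$ and $u_{\xi,r}(X)=r^{-k-1}u(\xi+rX)$. All balls are centred on $\RR^n$ and lie in the ball where the problem is posed.

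\subsection{Comparison of different balls}

Let $u$ be continuous on the closure of $B_r^+(\xi)$. Let $h_{\xi,r}$ be the Poisson integral in $B_r(\xi)$ of the odd extension in $y$ of $u$. We set
\[
V_{\xi,r}=u-h_{\xi,r},\qquad P_{\xi,r}=-\partial_yh_{\xi,r}(\cdot,0),\qquad \mu(\xi,r)=\sup_{B'_r(\xi)}u,
\]
and $\widetilde P_{\xi,r}(x)=r^{-k}P_{\xi,r}(\xi+rx)$. The potential $V_{\xi,r}$ is bounded and harmonic in $B_r^+(\xi)$. It equals $u$ on $B'_r(\xi)$ and $0$ on the open upper hemisphere. Hence
\begin{equation}\label{eq:V}
0\le V_{\xi,r}\le\mu(\xi,r)\quad\text{in }B_r^+(\xi).
\end{equation}

We shall need $P_{\xi,r}$ in the complex domain. The \emph{Lie norm} of $z=a+ib$, with $a,b$ real vectors, is defined by $\|z\|^2=|a|^2+|b|^2+2|a\wedge b|$. It is a complex norm \cite{Dr}, it satisfies $|z|\le\|z\|\le\sqrt2|z|$, and it equals $|z|$ on real vectors. Let $L_r=\{z\in\CC^n:\|z\|<r\}$. The next lemma is a quantitative form of a classical fact \cite{Si}; a proof is given in Appendix \ref{a:lie}.

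\begin{lem}\label{l:lie}
If $g$ is harmonic in $B_r$ and $|g|\le1$, then $f=\partial_yg(\cdot,0)$ extends holomorphically to $L_r$, and $|\partial^\alpha f|\le C_\alpha(r/\sigma)^{n+1}\sigma^{-|\alpha|-1}$ in $L_{r-\sigma}$ for $0<\sigma<r$.
\end{lem}

If $B_s(\zeta)\subset B_r(\xi)$, then $|h_{\zeta,s}-h_{\xi,r}|\le\mu(\xi,r)$ in $B_s(\zeta)$, by \eqref{eq:V} and the maximum principle. Therefore
\begin{equation}\label{eq:comp}
|\partial^\alpha(P_{\zeta,s}-P_{\xi,r})|\le C_\alpha(s/\sigma)^{n+1}\sigma^{-|\alpha|-1}\mu(\xi,r)\quad\text{in }\zeta+L_{s-\sigma}.
\end{equation}
Similarly, if $|u_{\xi,r}-U_p|\le\tau$ in $B_1^+$ for a polynomial $p$, then
\begin{equation}\label{eq:close}
\mu(\xi,r)\le\tau r^{k+1}\qquad\text{and}\qquad|\partial^\alpha(\widetilde P_{\xi,r}-p)|\le C_\alpha\tau\quad\text{in }L_{3/4}.
\end{equation}

\subsection{A superlinear estimate}

In this subsection $h$ is harmonic in $B_\sigma(\xi)$ and odd in $y$, $P=-\partial_yh(\cdot,0)$, and $V=u-h$. On $B'_\sigma(\xi)$ we have $V=u$, and $\partial_yV=P$ wherever $u>0$. We first locate the windows with a barrier of the kind used in \cite{FRS,SY}.

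\begin{lem}\label{l:barrier}
Assume that $|\nabla P|\le M$ in $B'_\sigma(\xi)$ and that $V\le s^2$ in $B_\sigma^+(\xi)$, where $0<s\le\sigma/2$. If $P(\xi)>(M+n+1)s$, then $u(\xi)=0$.
\end{lem}

\begin{proof}
The function $w=|x-\xi|^2-ny^2+(n+1)sy$ is harmonic. It is nonnegative on the bottom of the cylinder $B'_s(\xi)\times(0,s)$ and at least $s^2$ on the rest of its boundary. A positive maximum of $V-w$ would thus be attained at a point of the bottom where $u>0$. There $\partial_y(V-w)=P-(n+1)s>0$, which is impossible. Hence $u(\xi)\le w(\xi)=0$.
\end{proof}

\begin{prop}\label{p:gain}
Let $\sigma,\tau\in(0,1]$, $M\ge1$, and let $e\in\RR^n$ be a unit vector. Assume that $0\le V\le\tau$ in $B_\sigma^+(\xi)$ and that
\[
P\ge-\tau,\qquad|\nabla P|\le M,\qquad\partial_e^kP\ge1/M\qquad\text{in }B'_\sigma(\xi).
\]
Then $u(\xi)\le C\sigma^{-1}\tau^{1+\delta}$, where $C$ depends only on $n,k,M$.
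\end{prop}

\begin{proof}
Take $\xi=0$. If $\sqrt\tau>\sigma/4$, then $u(0)\le\tau\le4\sigma^{-1}\tau^{3/2}$ and we are done. Otherwise Lemma \ref{l:barrier} with $s=\sqrt\tau$, and the bound $P\ge-\tau$, give $|P|\le C\sqrt\tau$ on $W=\{u>0\}\cap B'_{\sigma/2}$.

If $f^{(k)}\ge1$ on an interval, then $\{|f|\le t\}$ has measure at most $C_kt^{1/k}$; see \cite{CCW}. So every line parallel to $e$ meets $W$ in a set of measure at most $C\ell$, where $\ell=\tau^{1/(2k)}$. The Poisson integral $\omega$ of the characteristic function of $W$ in the upper half-space then satisfies
\[
\omega(x,y)\le C\ell\int_{\RR^{n-1}}\frac{y\,dt}{(y^2+|t|^2)^{(n+1)/2}}\le\frac{C\ell}y .
\]
Since $\omega\le1$, we also have $\omega\le C\sqrt{\ell/y}$. The harmonic measure of the hemisphere in $B_{\sigma/2}^+$ is at most $Cy/\sigma$ in $B^+_{\sigma/4}$. The maximum principle now gives
\begin{equation}\label{eq:Vsmall}
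V\le C\tau\big(\sqrt{\ell/y}+y/\sigma\big)\quad\text{in }B_{\sigma/4}^+.
\end{equation}
On $B'_\sigma$ we have $\partial_yV=P\ge-\tau$ where $u>0$, and $\partial_yV\ge0$ where $u=0$, because $V\ge0$. Hence $V(x,|y|)+\tau|y|$ is subharmonic in $B_\sigma$. Averaging it over $B_\rho$ with $\rho=\sigma\ell^{1/3}/4$ and using \eqref{eq:Vsmall}, we get
\[
u(0)\le C\tau\big(\sqrt{\ell/\rho}+\rho/\sigma\big)\le C\sigma^{-1}\tau\ell^{1/3}=C\sigma^{-1}\tau^{1+\delta}.\qedhere
\]
\end{proof}

\section{Solutions with a prescribed expansion}

Let $p$ and $N$ be as in Theorem \ref{t:jet}, and let $p_0$ be the lowest homogeneous part of $p$. Then $p_0\ge0$. We fix a unit vector $e$ with $p_0(e)>0$, so that $\partial_e^kp_0$ is a positive constant. As $r\to0$, the polynomials $p^r=r^{-k}p(r\,\cdot)$ converge to $p_0$ and satisfy $p^r\ge-Cr^{N-k}$ in $B_1'$.

\subsection{Passing from one scale to the next}

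Let $\Pi$ be the space of real polynomials on $\RR^n$ of degree at most $N$, with the norms $|q|_r=\sup_{B_r}|U_q|$. There is $C_1=C_1(n,N)$ with the following properties for all $r>0$ and $\lambda\in(0,\frac14]$. First, $|q|_r\le C_1\lambda^{-N-1}|q|_{\lambda r}$. Second, if $g$ is harmonic and odd in $y$ in $B_{r/2}$, with $|g|\le1$, and $U_q$ is its Taylor polynomial of degree $N+1$, then
\begin{equation}\label{eq:taylor}
|q|_r\le C_1\qquad\text{and}\qquad|g-U_q|\le C_1\lambda^{N+2}\quad\text{in }B_{\lambda r}.
\end{equation}
We fix $\lambda\le\frac14$ with $C_1\lambda^\delta\le\frac12$, so that also $C_1\lambda^{1-\delta}\le\frac12$. For a small $r_0>0$ we set
\[
K=3C_1,\qquad r_i=\lambda^ir_0,\qquad\eps_i=r_0^{-\delta}r_i^{N+1+\delta}\le r_i^{N+1}.
\]

\begin{lem}\label{l:step}
The following holds for all $i\ge0$ if $r_0$ is small. Let $u$ be a solution in $B_{2r_0}^+$ and let $q\in\Pi$ satisfy $|q|_{r_i}\le K\eps_i$ and $|u-U_{p+q}|\le\eps_i$ in $B_{r_i}^+$. Let $p+q'$ be the Taylor polynomial of degree $N$ of $P_{0,r_i/2}$ at $0$. Then
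\[
|q'-q|_{r_i}\le C_1\eps_i\qquad\text{and}\qquad|u-U_{p+q'}|\le\eps_{i+1}\quad\text{in }B_{r_{i+1}}^+.
\]
\end{lem}

\begin{proof}
Write $r=r_i$. Then $|u_{0,r}-U_{p^r}|\le(K+1)r^{N-k}$ in $B_1^+$. By \eqref{eq:V} and \eqref{eq:close}, Proposition \ref{p:gain} applies to $u_{0,r}$ at all points of $B'_{1/2}$, with $P=\widetilde P_{0,r}$, $\sigma=\frac14$ and $\tau=Cr^{N-k}$. Since $N-k\ge1$, it gives
\[
\mu(0,r/2)\le Cr^{N+1+\delta}=Cr_0^\delta\eps_i\le\tfrac12\eps_{i+1}.
\]
The function $h_{0,r/2}-U_{p+q}$ is bounded by $\eps_i$ and has Taylor polynomial $U_{q'-q}$. So \eqref{eq:taylor} gives the first assertion and
\[
|h_{0,r/2}-U_{p+q'}|\le C_1\lambda^{N+2}\eps_i\le\tfrac12\eps_{i+1}\quad\text{in }B_{r_{i+1}}.
\]
The second assertion now follows from \eqref{eq:V}.
\end{proof}

For $q\in\Pi$, let $u^q$ be the solution in $B_{2r_0}^+$ which equals $U_{p+q}$ on the hemisphere. By the comparison principle, $q\mapsto u^q$ is continuous for the uniform norm.

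\begin{lem}\label{l:start}
If $r_0$ is small and $|q|_{r_0}\le K\eps_0$, then $|u^q-U_{p+q}|\le\eps_0$ in $B_{r_0}^+$.
\end{lem}

\begin{proof}
Let $v=(u^q)_{0,2r_0}$ and $P=(2r_0)^{-k}(p+q)(2r_0\,\cdot)$. The polynomial $P$ tends to $p_0$ as $r_0\to0$, uniformly in $q$, and $P\ge-\tau$ in $B_1'$ with $\tau=Cr_0^{N-k}$. Thus $U_P+\tau(1-y)$ is a supersolution, and $V=v-U_P$ satisfies $0\le V\le\tau$.

By Proposition \ref{p:gain}, $V\le C\sigma^{-1}\tau^{1+\delta}$ on $B'_{1-\sigma}$. The function $V$ vanishes on the hemisphere, and for small $\sigma$ the harmonic measure of $B_1'\setminus B'_{1-\sigma}$ is at most $C\sigma$ in $B^+_{1/2}$. Taking $\sigma=\tau^{\delta/2}$ we get $V\le C\tau^{1+\delta/2}$ in $B_{1/2}^+$. Scaling back, $|u^q-U_{p+q}|\le Cr_0^{\delta/2}\eps_0$ in $B_{r_0}^+$.
\end{proof}

\subsection{Proof of Theorems \ref{t:jet} and \ref{t:exist}}

\begin{proof}[Proof of Theorem \ref{t:jet}]
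Let $T_0$ be the identity of $\Pi$. Define the continuous map $T_{i+1}:\Pi\to\Pi$ by requiring that $p+T_{i+1}(q)$ be the Taylor polynomial of degree $N$ of the function $P_{0,r_i/2}$ associated with $u^q$. Consider the bounded open sets
\[
\Omega_0=\{q:|q|_{r_0}<K\eps_0\},\qquad\Omega_{i+1}=\{q\in\Omega_i:|T_{i+1}(q)|_{r_{i+1}}<K\eps_{i+1}\}.
\]
We prove by induction that
\begin{enumerate}[(a)]
\item $|u^q-U_{p+T_i(q)}|\le\eps_i$ in $B_{r_i}^+$ for $q\in\overline\Omega_i$;
\item $|T_i(q)|_{r_i}=K\eps_i$ for $q\in\partial\Omega_i$;
\item the Brouwer degree $\deg(T_i,\Omega_i,0)$ is $1$.
\end{enumerate}
For $i=0$, (a) is Lemma \ref{l:start} and the rest is clear. Assume (a)--(c) for $i$. Lemma \ref{l:step} gives (a) for $i+1$, and $|T_{i+1}-T_i|_{r_i}\le K\eps_i/3$ on $\overline\Omega_i$. For $q\in\overline\Omega_{i+1}$ it follows that
\[
|T_i(q)|_{r_i}\le\tfrac13K\eps_i+C_1\lambda^{-N-1}K\eps_{i+1}\le\tfrac56K\eps_i.
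\]
Hence $\overline\Omega_{i+1}\subset\Omega_i$, which gives (b) for $i+1$. The linear homotopy from $T_i$ to $T_{i+1}$ has no zero on $\partial\Omega_i$, and all zeros of $T_{i+1}$ in $\Omega_i$ lie in $\Omega_{i+1}$. This gives (c) for $i+1$.

The compact sets $\overline\Omega_i$ are therefore nonempty and nested. If $q$ lies in all of them, then $u=u^q$ satisfies $|u-U_p|\le(K+1)\eps_i$ in $B_{r_i}^+$ for every $i$. This is the required expansion. In particular $0$ is a contact point of frequency $k+1$.

If $0\notin\Gamma(u)$, then $u(\cdot,0)$ vanishes near $0$. The odd extension of $u$ is then harmonic near $0$, with Taylor polynomial $U_p$ of degree $N+1$. Hence $0\le-\partial_yu(x,0)=p(x)+O(|x|^{N+1})$, and $\liminf|x|^{-N}p(x)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exist}]
If $p_0(v)=0$ with $v\ne0$, apply Theorem \ref{t:jet} to $p=p_0-(v\cdot x)^{k+1}$ with $N=k+1$. The rescaling $u_{0,r}$ of the resulting solution satisfies (i).

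Conversely, suppose that $p_0>0$ away from $0$ and that $u$ has blow-up $U_{p_0}$ at $0$. By \eqref{eq:V}, \eqref{eq:close} and Lemma \ref{l:barrier}, $u_{0,r}(x,0)=0$ for $|x|=\frac12$ and all small $r$. So $0$ is an interior point of the contact set.
\end{proof}

\section{The dimension bound}

In this section $n\ge2$ and we write $z=(z_1,z')\in\CC\times\CC^{n-1}$.

\subsection{The defect of vanishing along a hypersurface}

For a holomorphic function $F$ we set $G_F=\partial_1^{k-1}F/k!$, $Z_F=\{G_F=0\}$, and
\[
D(F,t)=\sup\{|\partial^\alpha F(z)|:\ z\in Z_F\cap L_t,\ |\alpha|\le k-1\},
\]
with $\sup\emptyset=0$. If $|\partial_1G_F-1|\le\frac12$ in $L_t$, the convexity of $L_t$ gives
\begin{equation}\label{eq:inj}
|G_F(z)-G_F(w)|\ge\tfrac12|z_1-w_1|\quad\text{for }z,w\in L_t\text{ with }z'=w'.
\end{equation}
In that case $Z_F\cap L_t$ is a holomorphic graph over an open subset of $\CC^{n-1}$. In the next three lemmas, $\eta_0>0$ and $C$ depend only on $n$ and $k$.

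\begin{lem}\label{l:sign}
Let $t\le1$ and let $F$ be holomorphic in $L_t$ and real on $B'_t$. Assume that $|G_F-x_1|\le t/4$ and $|\partial^\alpha(F-x_1^k)|\le\eta_0$ for $|\alpha|=k$ in $B_t'$. Then $F\ge-CD(F,t)$ in $B'_t$.
\end{lem}

\begin{proof}
Let $x\in B'_t$ and suppose that $G_F(x)\ge0$; the other case is symmetric. Then $x_1\ge-t/4$. Since $G_F(-te_1/2)<0$, the segment from $-te_1/2$ to $x$ contains a point $x^*\in Z_F$. Its unit direction $v$ has $v_1\ge\frac16$, so $\partial_v^kF>0$ if $\eta_0$ is small. Taylor's formula at $x^*$ along the segment gives the result.
\end{proof}

\begin{lem}\label{l:stab}
Let $F,H$ be holomorphic in $L_{t+s}$, where $t+s\le1$. Assume that $|\partial^\alpha(H-z_1^k)|\le\frac12$ and $|\partial^\alpha(F-H)|\le\eps\le s/2$ there, for $|\alpha|\le k$. Then $D(F,t)\le D(H,t+s)+C\eps$.
\end{lem}

\begin{proof}
If $z\in Z_F\cap L_t$, then $\zeta\mapsto\zeta-G_H(z+\zeta e_1)$ is a contraction of the disc $|\zeta|\le2\eps$. Its fixed point gives a point of $Z_H\cap L_{t+s}$ within distance $2\eps$ of $z$. The derivatives of $H$ up to order $k$ are bounded, and the estimate follows.
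\end{proof}

The last lemma is a three circles inequality on a curved hypersurface. Its constants do not deteriorate as $R/r$ tends to $1$ or to $\infty$. It is proved in Appendix \ref{a:three}.

\begin{lem}\label{l:three}
Let $0<r<R$ and $0<\eta\le\eta_0$. Let $f,g$ be holomorphic in $L_R$, with $|\nabla g|\le\eta$ in $L_R$ and $|g(z)|\le\eta|z|$ in $L_R\setminus L_r$. Put $Z=\{z\in L_R:z_1+g(z)=0\}$. If $|f|\le M_1$ on $Z$ and $|f|\le M_0$ on $Z\cap\overline{L_r}$, where $0<M_0<M_1$, then for $\lambda\in(0,1)$
\[
|f(z)|\le M_1(M_0/M_1)^{\lambda-C\eta}\quad\text{for }z\in Z\text{ with }\|z\|\le R^{1-\lambda}r^\lambda.
\]
\end{lem}

\subsection{Points of finite order}

Fix a small $\eta_1=\eta_1(n,k)>0$. We call a ball $B_r(\xi)$ \emph{good} if $|u_{\xi,r}-U_{x_1^k}|\le\eta_1$ in $B_1^+$. Consider a good ball and $F=\widetilde P_{\xi,r}$. By \eqref{eq:close} and Rouch\'e's theorem, $G_F(\cdot,z')$ has a zero in the disc $|z_1|<\frac18$ whenever $|z'|\le\frac14$. This point lies in $L_{1/2}$, and it is the only point of $Z_F\cap L_{1/2}$ over $z'$, by \eqref{eq:inj}.

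Scaling back, we obtain a holomorphic function $\gamma_{\xi,r}$ on $\{|z'-\xi'|\le r/4\}$ whose graph lies in $Z_{P_{\xi,r}}$. For $|\alpha|\le k-1$ we define $c^\alpha_{\xi,r}(z')=(\partial^\alpha P_{\xi,r})(\gamma_{\xi,r}(z'),z')$, and
\[
a(\xi,r)=\max_{|\alpha|\le k-1}\ r^{|\alpha|-k}\max_{|z'-\xi'|\le r/4}|c^\alpha_{\xi,r}(z')|,\qquad b(\xi,r)=r^{-k-1}\mu(\xi,r).
\]
All derivatives of $z_1^k$ of order less than $k$ vanish on $\{z_1=0\}$. So \eqref{eq:close} gives
\begin{equation}\label{eq:ab}
a(\xi,r)+b(\xi,r)\le C\sup_{B_1^+}|u_{\xi,r}-U_{x_1^k}|\le C\eta_1.
\end{equation}

\begin{lem}\label{l:good}
Let $B_r(\xi)$ be good.
\begin{enumerate}[\rm(i)]
\item We have $b(\xi,r/8)\le C\,(a(\xi,r)+b(\xi,r))^{1+\delta}$, with $C=C(n,k)$.
\item If $B_s(\zeta)$ is good, $4|\zeta-\xi|+s\le r$ and $s\ge\lambda r$, then
\[
r^{|\alpha|-k}|c^\alpha_{\zeta,s}-c^\alpha_{\xi,r}|\le C(n,k,\lambda)\,b(\xi,r)\quad\text{on }\{|z'-\zeta'|\le s/4\}.
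\]
\end{enumerate}
\end{lem}

\begin{proof}
By scaling we take $\xi=0$ and $r=1$. Since $D(P_{0,1},\frac14)\le a(0,1)$, Lemma \ref{l:sign} gives $P_{0,1}\ge-Ca(0,1)$ in $B'_{1/4}$. Then (i) follows from \eqref{eq:V} and Proposition \ref{p:gain} with $\sigma=\frac18$.

For (ii), the point $z=(\gamma_{\zeta,s}(z'),z')$ lies in $\zeta+L_{s/2}\subset L_{1/2}$. By \eqref{eq:comp}, the derivatives of $P_{\zeta,s}-P_{0,1}$ of order less than $k$ are at most $Cb(0,1)$ at $z$. So \eqref{eq:inj} gives $|\gamma_{\zeta,s}(z')-\gamma_{0,1}(z')|\le Cb(0,1)$. The derivatives of $P_{0,1}$ up to order $k$ are bounded in $L_{1/2}$, and (ii) follows.
\end{proof}

Until the end of \S\ref{s:flat} we assume that $0$ is a contact point of frequency $k+1$ with $p_0=x_1^k$, and we omit the centre $0$ from the notation. By Theorem \ref{t:known} and \eqref{eq:ab}, all small balls $B_r$ are good and $a(r)+b(r)=O(r^\beta)$ for some $\beta>0$.

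\begin{dfn}
The point $0$ has \emph{infinite order} if $a(r)+b(r)=O(r^\beta)$ for every $\beta>0$. Otherwise it has \emph{finite order}.
\end{dfn}

\begin{prop}\label{p:expansion}
If $0$ has finite order, there are an integer $\nu\ge1$ and homogeneous polynomials $Q_\alpha$, $|\alpha|\le k-1$, not all zero, such that as $r\to0$
\[
b(r)=o(r^\nu),\qquad r^{|\alpha|-k-\nu}c^\alpha_r(rz')\to Q_\alpha(z')\quad\text{uniformly for }|z'|\le\tfrac14.
\]
\end{prop}

\begin{proof}
Let $\beta^*\in(0,\infty)$ be the supremum of the exponents $\beta$ with $a+b=O(r^\beta)$. By Lemma \ref{l:good}(i), $b(r)=O(r^{\beta'})$ for some non-integer $\beta'>\beta^*$.

We use Campanato's summation argument. Fix $\alpha$, and put $s=k-|\alpha|+\beta'$ and $f_i=c^\alpha_{2^{-i}}$ for $i\ge i_0$, with $i_0$ large. By Lemma \ref{l:good}(ii), $|f_{i+1}-f_i|\le C2^{-is}$ for $|z'|\le2^{-i}/8$. Write $f_{i+1}-f_i=S_i+R_i$, where $S_i$ is the Taylor polynomial of degree $\lfloor s\rfloor$. Cauchy's estimates and the Schwarz lemma give, for $|z'|\le2^{-j}/4$,
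\[
|S_i|\le C2^{-is}2^{(i-j)\lfloor s\rfloor}\quad(i\ge j),\qquad|R_i|\le C2^{-is}2^{(i-j)\lceil s\rceil}\quad(i<j).
\]
Since $s$ is not an integer, both bounds sum to $O(2^{-js})$. Let $q_\alpha$ be the sum of all the $S_i$ and of the Taylor polynomial of $f_{i_0}$ of degree $\lfloor s\rfloor$. We obtain
\[
|c^\alpha_r-q_\alpha|\le Cr^{k-|\alpha|+\beta'}\quad\text{for }|z'|\le r/4,
\]
first for $r=2^{-j}$, and then for all small $r$ by Lemma \ref{l:good}(ii).

The $q_\alpha$ are not all zero, because $\beta'>\beta^*$. Let $\nu$ be the least integer such that some $q_\alpha$ has a nonzero homogeneous part of degree $k-|\alpha|+\nu$, and let the $Q_\alpha$ be these parts. Then $\nu<\beta'$, which gives both limits. Finally $\nu\ge1$, because $a(r)\to0$.
\end{proof}

A unit vector $v$ is \emph{tangent} to $E\subset\RR^n$ at $\xi$ if $(\xi_j-\xi)/|\xi_j-\xi|\to v$ for some points $\xi_j\in E\setminus\{\xi\}$ converging to $\xi$.

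\begin{prop}\label{p:tangent}
Assume that $0$ has finite order. Let $E\subset\RR^n$ and $\bar r>0$ be such that $B_r(\xi)$ is good for all $\xi\in E$ and $r\le\bar r$. If $v$ is tangent to $E$ at $0$, then $Q_\alpha(v')=0$ for all $\alpha$.
\end{prop}

\begin{proof}
Let $\xi_j\in E$ tend to $0$ with $\xi_j/|\xi_j|\to v$, and put $s_j=8|\xi_j|$. By Lemma \ref{l:good}(ii) and Proposition \ref{p:expansion}, for each fixed $\lambda\in(0,\frac12]$ we have $b(\xi_j,\lambda s_j)=o(s_j^\nu)$ and
\[
s_j^{-\nu}a(\xi_j,\lambda s_j)\to\Phi(\lambda):=\max_\alpha\ \lambda^{|\alpha|-k}\max_{|z'-v'/8|\le\lambda/4}|Q_\alpha(z')|.
\]
Suppose that $Q_\alpha(v')\ne0$ for some $\alpha$. Then $\Phi(\lambda)\ge c/\lambda$ with $c>0$, so we can fix $\lambda$ with $\Phi(\lambda/8)>4\Phi(\lambda)$. For a large $j$, let $a_i$ and $b_i$ be the values of $a$ and $b$ at $(\xi_j,8^{-i}\lambda s_j)$. Put $q_i=a_{i+1}/a_i$ and $e_i=b_i/a_i$. Then $a_0>0$, $q_0\ge4$, and $e_0$ is as small as we wish. We show that this growth persists at all smaller scales.

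By Hadamard's three circles theorem, for a fixed good ball the logarithm of
\[
t\mapsto\max_\alpha\ t^{|\alpha|-k}\max_{|z'-\xi'|\le t/4}|c^\alpha_{\xi,r}(z')|
\]
is a convex function of $\log t$ for $t\le r$. With Lemma \ref{l:good}(ii) this gives $(a_{i+1}-Cb_i)_+^2\le a_i(a_{i+2}+Cb_i)$. Using also Lemma \ref{l:good}(i), we see that $q_i\ge2$ and $e_i\le1$ imply
\[
q_{i+1}\ge q_i-Ce_i,\qquad e_{i+1}\le Ca_i^\delta,
\]
with $C=C(n,k)$. Suppose that $q_l\ge2$ and $e_l\le1$ for all $l\le i$. Then $a_l\le C2^{l-i}\eta_1$ by \eqref{eq:ab}. If $\eta_1$ and $e_0$ are small, it follows that
\[
e_{i+1}\le C\eta_1^\delta\le1,\qquad q_{i+1}\ge4-Ce_0-C\eta_1^\delta\ge2.
\]
By induction $a_i\ge2^ia_0$ for all $i$, which contradicts \eqref{eq:ab}.
\end{proof}

\subsection{Points of infinite order}\label{s:flat}

\begin{prop}\label{p:flat}
If $0$ has infinite order, then $0\notin\Gamma(u)$.
\end{prop}

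We shall follow the radii at which the defect crosses a rapidly decreasing sequence of levels. By Proposition \ref{p:gain}, one holomorphic function describes the defect across three consecutive levels. The three circles inequality then limits its rate of decay.

\begin{proof}
In this proof constants may depend on $u$, but not on the parameters $r_0$ and $j$ introduced below. We have $\mu(r)=O(r^\beta)$ for all $\beta$. Summing \eqref{eq:comp} over dyadic radii, we find for small $r$ and every $\beta$
\begin{equation}\label{eq:smooth}
\sup_{L_{r/2}}|\partial^\alpha P_r|\le C\quad(|\alpha|\le k+1),\qquad\partial^\alpha(P_r-z_1^k)(0)=O(r^\beta)\quad(|\alpha|\le k).
\end{equation}
For the second estimate we used that these derivatives tend to $0$ with $r$, by \eqref{eq:close}.

Let $A=n+k+3$. Fix $\kappa>0$ with $(1+\kappa)^5<1+\delta$, and then $S\ge2$ with $S\kappa>A$ and $S(1+\delta)-1>S(1+\kappa)^5$. For a small $r_0>0$, set
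\[
\sigma_j=r_0^{4(1+\kappa)^j},\qquad\eps_j=\sigma_j^S.
\]
For any given $C$ and for $r_0$ small enough, we have for all $j$
\begin{equation}\label{eq:param}
C\sigma_{j+2}^{-A}\eps_{j+4}\le\eps_{j+3},\qquad C\sigma_j^{-1}\eps_j^{1+\delta}\le\eps_{j+5},\qquad C\eps_{j+1}\le\eps_j.
\end{equation}

\smallskip
\emph{Step 1: choice of the radii.} We construct radii $r_j$ with $r_{j+1}\le r_j-3\sigma_j$ and
\begin{equation}\label{eq:ind}
r_j\ge8\sigma_j^{1/2},\qquad\mu(r_j)\le\eps_{j+4}.
\end{equation}
For $j=0$, \eqref{eq:ind} holds if $r_0$ is small. Suppose that $r_0,\dots,r_j$ have been chosen, and write $F_i=P_{r_i}$. By \eqref{eq:comp} and \eqref{eq:param}, for $i\le j$ and $\sigma_{i+2}\le\sigma<s\le r_i$,
\begin{equation}\label{eq:E1}
|\partial^\alpha(F_i-P_s)|\le\eps_{i+3}\quad\text{in }L_{s-\sigma},\qquad|\alpha|\le k+1.
\end{equation}
Write $F_j=P_{2r_0}+(F_0-P_{2r_0})+\sum_{i<j}(F_{i+1}-F_i)$, and estimate the three terms by \eqref{eq:smooth}, \eqref{eq:comp} and \eqref{eq:E1} respectively. This shows that the derivatives of $F_j$ of order $k+1$ are bounded by $C$ in $L_{r_j-\sigma_j}$. By \eqref{eq:E1} with $s=8\sigma_j^{1/2}$ and by \eqref{eq:smooth}, we also have $|\partial^\alpha(F_j-z_1^k)(0)|\le\eps_j$ for $|\alpha|\le k$. Hence
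\begin{equation}\label{eq:E2}
|\partial^\alpha(F_j-z_1^k)(z)|\le C\big(\eps_j+|z|^{k+1-|\alpha|}\big)\quad\text{in }L_{r_j-\sigma_j},\qquad|\alpha|\le k.
\end{equation}
We define
\[
\rho_j=\sup\{t\le r_j-2\sigma_j:\ D(F_j,t)\le\eps_j\},\qquad r_{j+1}=\rho_j-\sigma_j.
\]
To bound $\rho_j$ from below, let $\theta\in(0,\frac12]$ and $t=\min(\sigma_j^\theta,r_j/8)\ge\sigma_j^{1/2}$. Lemma \ref{l:stab} and \eqref{eq:E1} give
\[
D(F_j,t)\le D(P_{8t},2t)+C\eps_{j+3}\le a(8t)+C\eps_{j+3}.
\]
Since $0$ has infinite order, we conclude that
\begin{equation}\label{eq:E3}
\rho_j\ge\min(\sigma_j^\theta,r_j/8)\quad\text{whenever $\sigma_j$ is small enough in terms of $\theta$.}
\end{equation}
For $\theta=\frac12$ this applies to all $j$ if $r_0$ is small. Thus $\rho_j\ge\sigma_j^{1/2}$ and $r_{j+1}\ge\rho_j/2\ge8\sigma_{j+1}^{1/2}$.

As the balls $L_t$ are open, $D(F_j,\rho_j)\le\eps_j$. By \eqref{eq:E2} and Lemma \ref{l:sign}, $F_j\ge-C\eps_j$ in $B'_{\rho_j}$. Also $0\le V_{r_j}\le\eps_j$. Proposition \ref{p:gain}, applied at the points of $B'_{r_{j+1}}$ with $\sigma=\sigma_j$, yields
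\[
\mu(r_{j+1})\le C\sigma_j^{-1}\eps_j^{1+\delta}\le\eps_{j+5}.
\]
This proves \eqref{eq:ind} for $j+1$.

\smallskip
\emph{Step 2: a convexity inequality.} Let $R=\rho_j$ and $r=\rho_{j+2}-2\sigma_{j+2}$. Note that $r\ge\frac12\sigma_{j+2}^{1/2}\ge\sigma_j^{3/4}$. By Lemma \ref{l:stab} and \eqref{eq:E1},
\[
D(F_j,r+\sigma_{j+2})\le D(F_{j+2},\rho_{j+2})+C\eps_{j+3}\le2\eps_{j+2}.
\]
By \eqref{eq:E2}, Lemma \ref{l:three} applies to $g=G_{F_j}-z_1$ with $\eta=C\rho_j$. We use it for $f=\partial^\alpha F_j$, $|\alpha|\le k-1$, with $M_1=\eps_j$ and $M_0=2\eps_{j+2}$. It gives $D(F_j,t_j)\le\eps_{j+1}/2$ for $t_j=R^{1-\lambda_j}r^{\lambda_j}$, where
\[
\lambda_j=\frac{\log(2\eps_j/\eps_{j+1})}{\log(\eps_j/(2\eps_{j+2}))}+C\rho_j=\frac1{2+\kappa}+O\Big(\rho_j+\frac1{|\log\eps_j|}\Big).
\]
Since $t_j-2\sigma_j\le r_{j+1}-\sigma_j$, we may use Lemma \ref{l:stab} and \eqref{eq:E1} again:
\[
D(F_{j+1},t_j-3\sigma_j)\le D(F_j,t_j-2\sigma_j)+C\eps_{j+3}\le\eps_{j+1}.
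\]
As $t_j-3\sigma_j\le r_{j+1}-2\sigma_{j+1}$, this shows that $\rho_{j+1}\ge t_j-3\sigma_j$. Put $d_j=\log(\rho_j/\rho_{j+1})>0$. Taking logarithms and using $t_j\ge r\ge\sigma_j^{3/4}$, we get $d_j\le\lambda_j(d_j+d_{j+1})+C\sigma_j^{1/4}$. Therefore
\begin{equation}\label{eq:conv}
d_{j+1}\ge(1+\kappa-\omega_j)d_j-C_2\sigma_j^{1/4},\qquad\omega_j=C_2\Big(\rho_j+\frac1{|\log\eps_j|}\Big),
\end{equation}
for a constant $C_2$. We take $r_0$ so small that $\omega_j\le\kappa/4$ for all $j$, and keep it fixed from now on.

\smallskip
\emph{Step 3: conclusion.} Suppose that $0\in\Gamma(u)$. Then $\mu(r)>0$ for all $r>0$, so \eqref{eq:ind} forces $r_j\to0$ and $\sum d_j=\infty$. Since $\sum\sigma_j^{1/4}<\infty$, there is $J$ with $C_2\sigma_J^{1/4}\le\kappa d_J/4$. By \eqref{eq:conv} and induction, $d_{j+1}\ge(1+\kappa/2)d_j$ for all $j\ge J$.

It follows that $\sum\omega_j$ and $\sum\sigma_j^{1/4}/d_j$ converge. Using \eqref{eq:conv} once more, we obtain $d_j\ge c(1+\kappa)^j$ for some $c>0$. On the other hand, \eqref{eq:E3} and $r_{j+1}\ge\rho_j/2$ show that, for every $\theta\in(0,\frac12]$ and all large $j$,
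\[
d_j\le\max\big(\theta|\log\sigma_{j+1}|,\log16\big).
\]
Thus $d_j=o((1+\kappa)^j)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:size}}

\begin{proof}[Proof of Theorem \ref{t:size}]
Write $|\cdot|_\infty$ for the uniform norm on $B_1^+$, and fix $\eta_2\in(0,\frac12)$ with $4\eta_2|U_{x_1^k}|_\infty\le\eta_1$. For an integer $l\ge2$ and a nonzero homogeneous polynomial $q$ of degree $k$ with rational coefficients, let
\[
E=\big\{\xi\in\Gamma_{k+1}(u)\cap B'_{1-1/l}:\ |u_{\xi,r}-U_q|_\infty\le\eta_2|U_q|_\infty\text{ for all }r\le1/l\big\}.
\]
By Theorem \ref{t:known}, these countably many sets cover $\Gamma_{k+1}(u)$. Fix one of them. We claim that for each $\xi\in E$ there is a two-dimensional subspace of $\RR^n$ containing no vector tangent to $E$ at $\xi$.

Let $v$ be tangent to $E$ at $\xi$. We have $|u(\zeta+X)|\le C|X|^{k+1}$ for all $\zeta\in E$ and $|X|\le1/l$. Passing to the blow-up at $\xi$ gives $|U_{p_\xi}(v+X)|\le C|X|^{k+1}$. So $p_\xi$ vanishes to order $k$ at $v$. Since it is homogeneous of degree $k$, this means that $v$ belongs to the linear space $Y=\{w:p_\xi(\cdot+w)=p_\xi\}$. If $\dim Y\le n-2$, any plane orthogonal to $Y$ proves the claim.

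Otherwise $\dim Y=n-1$. After a translation, a rotation and multiplication of $u$ by a positive constant, we have $\xi=0$ and $p_\xi=x_1^k$. For $\zeta\in E$ and $r\le1/l$,
\[
|u_{\zeta,r}-U_{x_1^k}|_\infty\le2\eta_2|U_q|_\infty\le4\eta_2|U_{x_1^k}|_\infty\le\eta_1,
\]
so $B_r(\zeta)$ is good. By Proposition \ref{p:flat}, the free boundary point $0$ has finite order. Every tangent vector satisfies $v_1=0$, and $Q_\alpha(v')=0$ for all $\alpha$ by Proposition \ref{p:tangent}. Choose $w\in\RR^{n-1}\setminus\{0\}$ at which some $Q_\alpha$ is nonzero. By homogeneity, the plane spanned by $e_1$ and $(0,w)$ contains no tangent vector. The claim is proved.

The set of vectors tangent to $E$ at $\xi$ is compact. Hence, for each $\xi\in E$, there are an integer $i$ and a plane $\pi$ in a fixed countable dense family such that
\[
\operatorname{dist}(\zeta-\xi,\pi)\ge|\zeta-\xi|/i\quad\text{for all }\zeta\in E\cap B'_{1/i}(\xi).
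\]
Consider the points of $E$ which share the same $(i,\pi)$ and lie in a given set of diameter less than $1/i$. They form a Lipschitz graph over a subset of $\pi^\perp$, which extends to a Lipschitz graph over $\pi^\perp$. Countably many such graphs cover $E$, and $\dim\pi^\perp=n-2$.

For the last assertion, take the solution given by Theorem \ref{t:exist} for $n=2$ and $p_0=x_1^{2m}$, and regard it as a function on $B_1^+\subset\RR^{n+1}$ independent of $x_3,\dots,x_n$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l:lie}}\label{a:lie}

By scaling, let $r=1$. We use the Lie norm on $\CC^{n+1}$ and the complex bilinear dot product. Let $\omega$ be a real unit vector and $Z=a+ib$. If $(Z-\omega)\cdot(Z-\omega)=0$, then $\omega-a$ is orthogonal to $b$ and has the same length. So $|a\cdot(\omega-a)|\le|a\wedge b|$, and
\[
\|Z\|^2\ge|a|^2+|\omega-a|^2+2a\cdot(\omega-a)=1.
\]
Hence, for any $Z$, the polynomial $\zeta\mapsto(\zeta Z-\omega)\cdot(\zeta Z-\omega)$ factors as $(1-\zeta t_1)(1-\zeta t_2)$ with $|t_1|,|t_2|\le\|Z\|$. For $\|Z\|<1$ we get $|(Z-\omega)\cdot(Z-\omega)|\ge(1-\|Z\|)^2$.

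The Poisson kernel $c_n(1-Z\cdot Z)\big((Z-\omega)\cdot(Z-\omega)\big)^{-(n+1)/2}$ therefore extends holomorphically to the convex set $\{\|Z\|<1\}$. So does $g$, and $|g(Z)|\le C(1-\|Z\|)^{-n-1}$. Cauchy's estimates on the polydisc with centre $(z,0)$ and radius $\sigma/(2n+2)$ complete the proof.\qed

\section{Proof of Lemma \ref{l:three}}\label{a:three}

Let $z^0\in Z$ with $\|z^0\|\le R^{1-\lambda}r^\lambda$. We may assume that $\|z^0\|>r$. By \eqref{eq:inj}, applied to $z_1+g$, the set $Z$ is a holomorphic graph. Let $\mathcal D$ be the set of $w\in\CC$ for which there is a point $z(w)\in Z$ with
\[
z(w)'=e^w(z^0)',\qquad r<\|z(w)\|<R.
\]
Then $\mathcal D$ is open, $z(w)$ is holomorphic on $\mathcal D$, and $z(0)=z^0$. We first show that
\begin{equation}\label{eq:dist}
\big|\log\|z(w)\|-\log\|z^0\|-\operatorname{Re}w\big|\le\eta'|w|\quad\text{on }\mathcal D,\qquad\eta'=C\eta.
\end{equation}
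On $Z\setminus L_r$ we have $|z_1|\le\eta|z|$, so $\|z\|=(1+O(\eta))\|(0,z')\|$. This proves \eqref{eq:dist} for $|w|\ge1$. For $|w|\le1$, the bound on $\nabla g$ in the convex set $L_R$ gives
\[
|z_1(w)-z^0_1|\le2\eta\,|z(w)'-(z^0)'|\le C\eta|w||z^0|.
\]
Also $|(e^w-1)z_1^0|\le C\eta|w||z^0|$. Thus $|z(w)-e^wz^0|\le C\eta|w||z^0|$, and \eqref{eq:dist} follows.

Put $\ell=\log(R/r)$, write $w=\ell(p+iq)$ with $p,q$ real, and define on $\mathcal D$
\[
\psi(w)=\frac1\ell\log\frac{\|z(w)\|}r\in(0,1),\qquad v(w)=\frac{\log(|f(z(w))|/M_0)}{\log(M_1/M_0)}\le1.
\]
The function $v$ is subharmonic. When $w$ tends to a finite boundary point of $\mathcal D$, every limit of $\|z(w)\|$ is $r$ or $R$, so $\limsup(v-\psi)\le0$.

By \eqref{eq:dist}, $|\psi-\psi(0)-p|\le\eta'(|p|+|q|)$. If $\eta'\le\frac13$, this gives $|p|\le2+|q|/2$ and $p^2\le8+q^2/2$ on $\mathcal D$. The harmonic function $H=\psi(0)+p+\eta'(12-p^2+q^2)$ therefore satisfies
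\[
H-\psi\ge\eta'\big(2+\tfrac12q^2-\tfrac32|q|\big)>0\quad\text{on }\mathcal D,
\]
and $H\to+\infty$ as $|w|\to\infty$ in $\mathcal D$. The maximum principle yields $v(0)\le H(0)\le1-\lambda+12\eta'$, which is the assertion.\qed

\end{document}
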